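\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts, amssymb, amsmath, amsthm}

\title{Banach--Mazur distances between subspaces of $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}\,}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\HS}{\mathrm{HS}}
\theoremstyle{plain}
\newtheorem{Trm}{Theorem}
\newtheorem{trma}{Theorem}
\newtheorem{Def}{Definition}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Rem}{Remark}
\renewcommand{\thetrma}{\Alph{trma}}

\begin{document}

\maketitle

\begin{abstract}
For every $1\le p<2$ we construct $n$-dimensional subspaces of $L_p$ whose Banach--Mazur distance to $l_p^n$ exceeds $n^{1/p-1/2}$ by a power of $n$. In particular, there are zonotopes in $\R^n$ at distance at least $cn^{14/27}$ from the cube. We also show that a zonoid is within distance $C(n\log n)^{2/3}$ of every symmetric convex body.
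\end{abstract}

\section{Introduction}

We estimate the largest Banach--Mazur distance between two $n$-dimensional subspaces of $L_p=L_p[0,\,1]$, where $1\le p<2$. Each such subspace is within distance $n^{1/p-1/2}$ of the Euclidean space. The question is whether the same bound holds, up to a constant or a logarithmic factor, for the distance between two of them, or at least for the distance to $l_p^n$. We show that the answer is negative for all $1\le p<2$. For $p=1$ we also improve the trivial upper estimate by a power of $n$. The lower estimate rests on a result about small singular values of a matrix composed with a random projection of tensor type.

Let us fix the notation. All spaces are real. The Euclidean norm and the inner product are denoted by $|\cdot|$ and $\langle\cdot,\,\cdot\rangle$. For a matrix $M$, we write $M^*$ for its transpose, $\|M\|$ for its Euclidean operator norm and $\|M\|_{\HS}$ for its Hilbert--Schmidt norm. Inequalities between symmetric matrices, on the whole space or on a subspace, are inequalities between their quadratic forms. The relation $a\lesssim b$ means that $a\le Cb$ with an absolute constant $C$. Throughout,
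$$
\alpha=\frac1p-\frac12\in\Bigl(0,\,\frac12\Bigr].
$$

\begin{Def}
The Banach--Mazur distance between $n$-dimensional normed spaces $X$ and $Y$ is
$$
d(X,\,Y)=\inf\|T\|_{X\to Y}\|T^{-1}\|_{Y\to X},
$$
where $T$ runs over all isomorphisms from $X$ onto $Y$. The distance between two origin-symmetric convex bodies is the distance between the spaces having them as unit balls.
\end{Def}

\begin{Def}
A zonotope is a Minkowski sum of finitely many segments centered at the origin. A zonoid is a limit of zonotopes in the Hausdorff metric.
\end{Def}

A finite-dimensional space embeds isometrically into $L_1$ if and only if the unit ball of its dual is a zonoid. We set
$$
D_p(n)=\sup\{d(X,\,Y):\;X,\,Y\subset L_p,\ \dim X=\dim Y=n\}.
$$

General references on the Banach--Mazur distance are \cite{tj_book, las_sz}. By John's theorem, $d(X,\,Y)\le n$ for arbitrary $n$-dimensional spaces, and Gluskin \cite{gluskin} showed that this order is attained. Lewis \cite{lewis1} proved that $d(X,\,l_2^n)\le n^{\alpha}$ for $X\subset L_p$. Since $l_2^n$ embeds into $L_p$ and $d(l_p^n,\,l_2^n)=n^\alpha$, we have
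\begin{align}
\label{trivial}
n^{\alpha}\le D_p(n)\le n^{2\alpha}.
\end{align}
Distances involving subspaces of $L_p$, and spaces with a given type or cotype, were studied in \cite{dmt, lewis2, bour_mil}. For instance, Davis, Milman and Tomczak-Jaegermann \cite{dmt} showed that $d(X,\,l_\infty^n)\lesssim\sqrt n\log n$ for $X\subset L_1$. As far as we know, it has remained open whether the left-hand side of \eqref{trivial} is the true order, and whether the exponent on the right can be lowered for $p=1$.

Much more is known about the distance from an arbitrary space $Y$ to $l_1^n$. Szarek \cite{szarek} found spaces with $d(Y,\,l_1^n)\gtrsim\sqrt n\log n$, and Tikhomirov \cite{tikh} obtained the exponent $5/9$. It was raised to $4/7$ and then to $5/8$ by Friedland \cite{fried1, fried2}; the exponent $5/8$ was also obtained by Hmadi \cite{hmadi}. Upper estimates were proved in \cite{bour_sz, gian}, and Friedland, Naor and Youssef \cite{fny} showed that $d(Y,\,l_1^n)\lesssim n^{2/3}$. These lower estimates use random polytopes, that is, random quotients of $l_1^K$. The corresponding construction for subspaces is of no use here, since a random $n$-dimensional subspace of $l_p^{2n}$ is uniformly isomorphic to $l_2^n$ for $p<2$.

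\begin{Trm}
\label{main1}
Let $1\le p<2$, $n\in\N$. Then there is an $n$-dimensional subspace $Y\subset L_p$ such that
$$
d(Y,\,l_p^n)\gtrsim n^{\frac{28}{27}\left(\frac1p-\frac12\right)}.
$$
\end{Trm}

\begin{Trm}
\label{main2}
Let $X$ be an $n$-dimensional subspace of $l_1^K$, and let $Y$ be an arbitrary $n$-dimensional normed space. Then
$$
d(X,\,Y)\le 2K^{2/3}.
$$
\end{Trm}

For $K=n$, Theorem \ref{main2} is the estimate of \cite{fny}. By Talagrand's theorem \cite{talagrand}, for $n\ge2$ every $n$-dimensional subspace of $L_1$ is within distance $2$ of a subspace of $l_1^K$ with $K\lesssim n\log n$. The space in Theorem \ref{main1} will consist of functions on a finite probability space. Therefore, by duality, we have

\begin{Cor}
\label{cor}
Let $n\ge 2$. Then
$$
n^{14/27}\lesssim D_1(n)\lesssim(n\log n)^{2/3}.
$$
There is a zonotope in $\R^n$ whose distance to the cube is $\gtrsim n^{14/27}$. The distance from an $n$-dimensional zonoid to any origin-symmetric convex body in $\R^n$ is $\lesssim(n\log n)^{2/3}$.
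\end{Cor}

Thus the left-hand side of \eqref{trivial} is not the true order for any $p<2$, and for $p=1$ neither side is. We do not determine the exact exponent of $D_p(n)$.

Let us describe the subspace used in Theorem \ref{main1}. Let $m$, $b\in\N$ satisfy
\begin{align}
\label{param}
3\mid m,\quad 2\mid b,\quad m^8\le b\le4m^8,\quad m\ge m_0,
\end{align}
where $m_0$ is a sufficiently large absolute constant. We set $N=bm/2$ and identify $\R^{2N}$ with $\R^b\otimes\R^m$. Consider orthogonal decompositions
$$
\R^b=V_+\oplus V_-,\quad\dim V_+=\frac b2,\qquad\R^m=W_+\oplus W_-,\quad\dim W_+=\frac{2m}3.
$$
The subspace $W_+$ is fixed, and $V_+$ is random and uniformly distributed. Let $P_\pm$ and $Q_\pm$ be the orthogonal projections onto $V_\pm$ and $W_\pm$. We set
\begin{align}
\label{h_def}
H=(V_+\otimes W_+)\oplus(V_-\otimes W_-),\quad\Pi=P_+\otimes Q_++P_-\otimes Q_-.
\end{align}
Then $\dim H=N$, and $\Pi$ is the orthogonal projection onto $H$. The space $H$ will be equipped with a mixed norm.

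For a matrix $M$ with $N$ columns and singular values $\sigma_1,\,\dots,\,\sigma_N$, we write
$$
\Phi(M)=\Bigl(\sum_{i=1}^N\max\{2-\sigma_i,\,0\}^2\Bigr)^{1/2}.
$$

\begin{Trm}
\label{edge}
There is an absolute constant $c>0$ with the following property. Let \eqref{param} hold, let $1\le\lambda\le m^{1/3}$, and let $X$ be a non-random $2N\times N$ matrix with $\|X\|_{\HS}^2\le\lambda^2N$. Then
$$
\mathbb P\bigl\{\Phi(\Pi X)^2<cN/\lambda\bigr\}\le2\exp(-cb^2/\lambda^4).
$$
\end{Trm}

The deduction of Theorem \ref{main1} follows the general scheme of \cite{gluskin, szarek, tikh, fried1}: a coefficient matrix is split into a sparse part and a part of small Euclidean norm, and a union bound is taken over the sparse parts. The use of small singular values in this context goes back to \cite{szarek}. The main new points are the subspace \eqref{h_def}, the treatment of $T$ and $T^{-1}$ through a single matrix, and Theorem \ref{edge}, in which the same random subspace is repeated $m$ times. The row and column structure of $H$ is akin to that of product codes (see, e.g., \cite{bs_sud}).

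Theorem \ref{edge} is proved in \S 2. In \S 3 we define the norm and approximate the vectors of $H$ by projections of vectors from a small finite set. The proofs of Theorems \ref{main1} and \ref{main2} are given in \S 4.

\section{Estimates for the singular values of a projected matrix}

We write $V_+=UV_0$, where $V_0$ is fixed and $U$ is distributed according to the Haar measure on $SO(b)$. If $f$ is a function on $SO(b)$ and $Z^*=-Z$, we set $\partial_Zf(U)=\frac{d}{ds}f(e^{sZ}U)\big|_{s=0}$.

\begin{trma}
\label{conc}
{\rm (see \cite{gr_mil}, \cite[Chapter 5]{meckes}).} Let $f$ be a real Lipschitz function on $SO(b)$ such that $|f(e^ZU)-f(U)|\le L\|Z\|_{\HS}$ for all $U$ and all $Z=-Z^*$. Then
$$
\mathbb P\{|f-\E f|\ge s\}\le2\exp(-cbs^2/L^2),\quad s>0,
$$
with an absolute constant $c>0$. In particular, the variance of $f$ is $\lesssim L^2/b$.
\end{trma}

Let $E_{ij}=e_ie_j^*\otimes I$, $1\le i,\,j\le b$. For a $2N\times2N$ matrix $M$ we set
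$$
\tau(M)=\frac1b\sum_{i,j}E_{ij}ME_{ji},\qquad M^{\Gamma}=\sum_{i,j}E_{ji}ME_{ji}.
$$
Thus $\tau(M)=I\otimes M_0$, where $M_0$ is the normalized partial trace of $M$ over $\R^b$. The map $\tau$ preserves the order and the trace. It commutes with left and right multiplication by matrices of the form $I\otimes R$, and it is invariant under conjugation by $O\otimes I$ for orthogonal $O$. The matrix $M^\Gamma$ is obtained by transposing each of the $m^2$ blocks of size $b\times b$ of $M$; hence $\|M^\Gamma\|\le m\|M\|$.

We denote
$$
J=I\otimes(Q_+-Q_-),\qquad\Omega=2\Pi-I=(P_+-P_-)\otimes(Q_+-Q_-).
$$
Then $J$ commutes with $\Pi$, and
\begin{align}
\label{tau_prop}
\E\Pi=\tau(\Pi)=\tfrac12I,\qquad\tau(\Omega M\Omega)=J\tau(M)J.
\end{align}

For a positive definite $2N\times2N$ matrix $B$, let $\Psi_B$ be the inverse of $\Pi B|_H$ on $H$, extended by zero to $H^\perp$. Equivalently,
\begin{align}
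\label{psi_def}
\Psi_B=F(F^*BF)^{-1}F^*,
\end{align}
where the columns of $F$ form a basis of $H$. The matrix $B^{1/2}\Psi_BB^{1/2}$ is an orthogonal projection of rank $N$.

The first lemma is a finite-dimensional form of operator-valued subordination \cite{voic}. As in \cite{pas_vas}, it is obtained by differentiating the invariance of the Haar measure.

\begin{Lem}
\label{subord}
Let $B$ be a non-random positive definite matrix with $\|B\|\,\|B^{-1}\|\le m^2$. We set $G=\E\Psi_B$, $A=\tau(G)$, $D=G^{-1}-B$. Then
\begin{align}
\label{d_est}
0\le D\le2A^{-1},\qquad D\ge\tfrac14A^{-1}\ \text{ on }\ \R^b\otimes W_+.
\end{align}
\end{Lem}

\begin{proof}
By homogeneity, we may assume that $I\le B\le\kappa I$, where $\kappa=m^2$. We write $\Psi=\Psi_B$, $\Xi=I-B\Psi$. Then $\kappa^{-1}\Pi\le\Psi\le B^{-1}$. Hence $D\ge0$ and, by \eqref{tau_prop},
\begin{align}
\label{ga_est}
(2\kappa)^{-1}I\le G\le I,\qquad(2\kappa)^{-1}I\le A\le I.
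\end{align}
Since $B^{1/2}\Psi B^{1/2}$ is an orthogonal projection, we also have
\begin{align}
\label{norms}
\|\Psi\|\le1,\quad\|\Xi\|\le\sqrt\kappa,\quad\|B\Psi\|\le\sqrt\kappa,\quad\|B\Xi^*\|\le\kappa.
\end{align}

Let $Z^*=-Z$, $\hat Z=Z\otimes I$. If $U$ is replaced by $e^{sZ}U$, then $H$ is replaced by $e^{s\hat Z}H$. Differentiating \eqref{psi_def}, we get
\begin{align}
\label{deriv}
\partial_Z\Psi=\Xi^*\hat Z\Psi-\Psi\hat Z\Xi,\qquad\partial_Z\Xi=-B\,\partial_Z\Psi.
\end{align}
The Haar measure is invariant, so $\E\partial_Z\Psi=0$. We take $\hat Z=E_{ij}-E_{ji}$, multiply this equality by $b^{-1}E_{ji}$ on the right and sum over $i$, $j$. This gives
\begin{align}
\label{sd}
\E\bigl[\Xi^*\tau(\Psi)-\Psi\tau(\Xi)\bigr]=\frac1b\,\E\bigl[\Xi^*\Psi^\Gamma-\Psi\,\Xi^\Gamma\bigr].
\end{align}
The norm of the right-hand side is at most $2m\sqrt\kappa/b$.

Now we replace $\tau(\Psi)$ and $\tau(\Xi)$ by their expectations $A$ and $L:=\E\tau(\Xi)$. By \eqref{norms} and \eqref{deriv},
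$$
\|\partial_Z\Psi\|_{\HS}\le2\sqrt{\kappa m}\,\|Z\|_{\HS},\qquad\|\partial_Z\Xi\|_{\HS}\le2\kappa\sqrt m\,\|Z\|_{\HS}.
$$
If $\tau(M)=I\otimes M_0$, then $|\langle M_0v,\,v'\rangle|\le b^{-1/2}\|M\|_{\HS}$ for unit vectors $v$, $v'\in\R^m$. We apply Theorem \ref{conc} to these functionals and sum the variances over $v'$ from an orthonormal basis. It follows that, for every unit vector $z\in\R^{2N}$,
$$
\E|(\tau(\Psi)-A)z|^2\lesssim\kappa m^2/b^2,\qquad\E|(\tau(\Xi)-L)z|^2\lesssim\kappa^2m^2/b^2.
$$
Notice that $\E\Xi^*=I-GB=GD$. Hence \eqref{norms} and \eqref{sd} yield $\|GDA-GL\|\lesssim\kappa m/b$. We set $D_0=A^{1/2}DA^{1/2}$. By \eqref{param} and \eqref{ga_est},
\begin{align}
\label{d0}
\|D_0-A^{1/2}LA^{-1/2}\|\lesssim\kappa^{5/2}m/b\le m^{-2}.
\end{align}

We have $\Omega\Psi\Omega=\Psi$. Further, $\Pi\Xi=0$ and $\Xi(I-\Pi)=I-\Pi$; therefore, $\Xi+\Omega\Xi\Omega=2(I-\Pi)$. From \eqref{tau_prop} we obtain
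$$
JAJ=A,\qquad L+JLJ=I.
$$
Together with \eqref{d0}, this implies that $\frac12I\le D_0+JD_0J\le2I$ for $m\ge m_0$. Since $D_0\ge0$, we get $D_0\le2I$. On $\R^b\otimes W_+$ the matrix $J$ is the identity, so $D_0\ge\frac14I$ there. This subspace is invariant under $A$, and \eqref{d_est} follows.
\end{proof}

We will apply Lemma \ref{subord} to $B=XX^*+\Theta$, where $X$ is a $2N\times N$ matrix and $\Theta=I\otimes\Theta_0$ is positive definite. In this case,
\begin{align}
\label{wood}
\E(I-X^*\Psi_BX)=I-X^*(XX^*+\Theta+D)^{-1}X=\bigl(I+X^*(\Theta+D)^{-1}X\bigr)^{-1}.
\end{align}

\begin{Lem}
\label{weak}
Let $B=XX^*+\Theta$ be as above, $\|B\|\,\|B^{-1}\|\le m^2$, and let $\tr(X^*\Theta^{-1}X)\le\rho N$, where $\rho\ge1$. Then
$$
\E\tr(I-X^*\Psi_BX)\ge\frac N{80\sqrt\rho}.
$$
\end{Lem}

\begin{proof}
We denote the left-hand side by $\varphi N$. Since $\tr(B\Psi_B)=N$, we have $\varphi N=\tr(\Theta G)=\tr(\Theta A)>0$. So at most $N/12$ eigenvalues of $\Theta^{1/2}A\Theta^{1/2}$ exceed $12\varphi$, and $A^{-1}\ge(12\varphi)^{-1}\Theta$ on a subspace of codimension at most $N/12$.

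The dimension of $\R^b\otimes W_+$ is $4N/3$. By \eqref{d_est}, $D\ge(48\varphi)^{-1}\Theta$ on a subspace of dimension at least $5N/4$. By the min-max principle, at least $5N/4$ eigenvalues of $\Theta^{-1/2}(\Theta+D)\Theta^{-1/2}$ are not less than $(48\varphi)^{-1}$. Hence
$$
(\Theta+D)^{-1}\le48\varphi\,\Theta^{-1}
$$
on a subspace of codimension at most $3N/4$ in $\R^{2N}$. The preimage of this subspace under $X$ has dimension at least $N/4$. In addition, $X^*\Theta^{-1}X\le8\rho I$ on a subspace of codimension at most $N/8$. Consequently, $X^*(\Theta+D)^{-1}X$ has at least $N/8$ eigenvalues not exceeding $384\varphi\rho$.

Taking the trace in \eqref{wood}, we get $8\varphi(1+384\varphi\rho)\ge1$. Thus $\varphi\ge1/16$ or $\varphi\ge(6144\rho)^{-1/2}$.
\end{proof}

Lemma \ref{weak} with $\Theta=I$ bounds the expectation of $\sum(1+\sigma_i^2)^{-1}$ from below, where $\sigma_i$ are the singular values of $\Pi X$. This sum may be large even if all $\sigma_i$ exceed $2$. To count the small singular values themselves, we change the Euclidean structures in $\R^N$ and $\R^m$.

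\begin{Lem}
\label{strong}
Let $1\le\lambda\le m^{1/3}$, $\|X\|_{\HS}^2\le\lambda^2N$, $\|X\|^2\le m^{3/2}$. Let $\nu$ be the number of singular values of $\Pi X$ that are less than $1$. Then $\E\nu\ge c_1N/\lambda$, where $c_1=7\cdot10^{-6}$.
\end{Lem}

\begin{proof}
Let $B=XX^*+I$, and let $G$, $A$, $D$ be as in Lemma \ref{subord}. As in \eqref{ga_est}, we have $(4m^{3/2})^{-1}I\le A\le I$. We define the non-random matrix
$$
C=(I+X^*AX)^{1/2}.
$$
Let $\Pi X=\sum_{i=1}^N\sigma_iu_iv_i^*$, where $\{u_i\}$ and $\{v_i\}$ are orthonormal bases of $H$ and $\R^N$. We set $R=\sum_{\sigma_i\ge1}\sigma_i^{-1}v_iu_i^*$. Then $R=R\Pi$, the matrix $I-RX$ has rank $\nu$, and
$$
R^*R\le2\Psi_B,\qquad RR^*\le2(I-X^*\Psi_BX).
$$
The first inequality gives $\E\|RA^{-1/2}\|_{\HS}^2\le2\,\tr(A^{-1}G)=4N$. By \eqref{d_est}, we have $I+D\le3A^{-1}$. Hence the second inequality and \eqref{wood} give $\E RR^*\le6C^{-2}$, and so $\E\|CR\|_{\HS}^2\le6N$. By the Cauchy--Schwarz inequality,
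\begin{align}
\label{cs}
\E\tr(CRA^{-1/2}R^*)\le5N.
\end{align}

Now we set
$$
t=10^{-6}\lambda^{-1},\quad X_1=XC^{-1/2},\quad\Theta=tA^{-1/2},\quad B_1=X_1X_1^*+\Theta.
$$
Then $tI\le B_1\le2m^{3/2}I$, so $\|B_1\|\,\|B_1^{-1}\|\le m^2$ for $m\ge m_0$. Since $\|A^{1/2}XC^{-1}\|\le1$,
$$
\tr(X_1^*\Theta^{-1}X_1)=t^{-1}\tr(C^{-1}X^*A^{1/2}X)\le t^{-1}\|A^{1/2}XC^{-1}\|_{\HS}\|X\|_{\HS}\le10^6\lambda^2N.
$$
By Lemma \ref{weak},
\begin{align}
\label{low}
\E\tr(I-X_1^*\Psi_{B_1}X_1)\ge12\cdot10^{-6}N/\lambda.
\end{align}

On the other hand, for every $N\times2N$ matrix $S$ with $S=S\Pi$,
\begin{align}
\label{var}
\tr(I-X_1^*\Psi_{B_1}X_1)\le\|I-SX_1\|_{\HS}^2+\tr(S\Theta S^*).
\end{align}
Indeed, the right-hand side equals $N-2\,\tr(SX_1)+\tr(SB_1S^*)$, and its minimum over such $S$ is attained at $S=X_1^*\Psi_{B_1}$.

Let $S_0=C^{1/2}R$. The matrix $I-S_0X_1=C^{1/2}(I-RX)C^{-1/2}$ has rank $\nu$. Let $P_0$ be the orthogonal projection onto its range, and let $S=(I-P_0)S_0$. Then $I-SX_1=P_0$. Therefore, the right-hand side of \eqref{var} is at most $\nu+t\,\tr(CRA^{-1/2}R^*)$. By \eqref{cs} and \eqref{low}, we get $\E\nu\ge(12-5)\cdot10^{-6}N/\lambda$.
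\end{proof}

Mirsky's inequality and the interlacing inequalities for singular values (see \cite{bhatia}) imply that
\begin{align}
\label{phi_prop}
|\Phi(M)-\Phi(M')|\le\|M-M'\|_{\HS},\qquad|\Phi(M)^2-\Phi(M')^2|\le4\,\mathrm{rank}\,(M-M').
\end{align}

\begin{proof}[Proof of Theorem \ref{edge}]
Let $X'$ be obtained from $X$ by replacing with zeros the singular values whose squares exceed $32\lambda^3/c_1$. Then
$$
\mathrm{rank}\,(X-X')\le\frac{c_1N}{32\lambda},\qquad\|X'\|^2\le32\lambda^3/c_1\le m^{3/2}.
$$
We set $f(U)=\Phi(\Pi X')$, $a=(c_1N/\lambda)^{1/2}$. By Lemma \ref{strong}, $\E f^2\ge a^2$. We have $\partial_Z\Pi=\hat Z\Pi-\Pi\hat Z$. By \eqref{phi_prop}, the function $f$ satisfies the condition of Theorem \ref{conc} with $L^2\lesssim m\lambda^3$. In particular, its variance is at most $1$, and $\E f\ge3a/4$ for $m\ge m_0$. Since $ba^2/L^2\gtrsim b^2/\lambda^4$, we have $f\ge a/2$ outside a set of probability at most $2\exp(-cb^2/\lambda^4)$. If $f\ge a/2$, then \eqref{phi_prop} gives $\Phi(\Pi X)^2\ge a^2/4-a^2/8=a^2/8$.
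\end{proof}

\section{The space and its discretization}

\subsection{The mixed norm}

Let
$$
\theta=(bm)^{-1/2},\qquad q=\lceil1/\theta\rceil.
$$
Let $x\in\R^b$ be a random vector with independent coordinates, each equal to $\theta^{-1/2}$, $-\theta^{-1/2}$ or $0$ with probabilities $\theta/2$, $\theta/2$ and $1-\theta$. Let $r$ be uniformly distributed on $\{1,\,\dots,\,m\}$ and independent of $x$. We set $\xi=\sqrt m\,x\otimes e_r$; then $\E\xi\xi^*=I$. In this section the subspace $V_+$ is fixed, and expectations are taken with respect to $\xi$ and its copies.

For $y=\sum_{r=1}^my_r\otimes e_r\in\R^b\otimes\R^m$ we define
\begin{align}
\label{norm_def}
\|y\|_\xi=\bigl(\E|\langle y,\,\xi\rangle|^p\bigr)^{1/p}=m^{-\alpha}\Bigl(\sum_{r=1}^m\E|\langle y_r,\,x\rangle|^p\Bigr)^{1/p}.
\end{align}
This is an $l_p$-sum of norms of Rosenthal's type \cite{rosenthal}. The space $(\R^{2N},\,\|\cdot\|_\xi)$ embeds isometrically into $L_p$.

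\begin{Lem}
\label{gener}
The random vector $g=\Pi J\xi\in H$ satisfies
$$
\bigl(\E\|g\|_\xi^p\bigr)^{1/p}\le(2/m)^\alpha\sqrt N,\qquad\E|\langle y,\,g\rangle|^p=\|Jy\|_\xi^p,\quad y\in H.
$$
\end{Lem}

\begin{proof}
The equality holds since $\langle y,\,g\rangle=\langle Jy,\,\xi\rangle$ for $y\in H$. Let $\xi'=\sqrt m\,x'\otimes e_{r'}$ be an independent copy of $\xi$, and let $\zeta=\langle\Pi J\xi,\,\xi'\rangle$. Then $\E\|g\|_\xi^p=\E|\zeta|^p$ and $\E\zeta^2=\|\Pi J\|_{\HS}^2=N$. We have
$$
\Pi J=P_+\otimes Q_+-P_-\otimes Q_-=P_+\otimes I-I\otimes Q_-.
$$
Hence $\zeta=0$ unless $r=r'$ or the supports of $x$ and $x'$ intersect. So $\mathbb P\{\zeta\ne0\}\le1/m+b\theta^2=2/m$, and H\"older's inequality gives the estimate.
\end{proof}

\begin{Lem}
\label{khin}
Let $a\in\R^b$, and let $z$ be obtained from $a$ by replacing with zeros $q$ coordinates of largest modulus. Then $|z|\le2\,\E|\langle a,\,x\rangle|$.
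\end{Lem}

\begin{proof}
Let $\mu$ be the $q$th largest of the numbers $|a_i|$; we may assume that $\mu>0$. We set $a_i'=\min\{|a_i|,\,\mu\}$, $\eta=\langle a',\,x\rangle$. The function $\E|\langle a,\,x\rangle|$ is convex and even in each $a_i$, so $\E|\eta|\le\E|\langle a,\,x\rangle|$. Further, $\E\eta^2=|a'|^2\ge\mu^2/\theta$, and
$$
\E\eta^4\le3|a'|^4+\theta^{-1}\mu^2|a'|^2\le4|a'|^4.
$$
By H\"older's inequality, $\E|\eta|\ge(\E\eta^2)^{3/2}(\E\eta^4)^{-1/2}\ge|a'|/2\ge|z|/2$.
\end{proof}

\subsection{The finite set}

\begin{trma}
\label{kashin}
{\rm (see \cite{kashin}, \cite[Chapter 6]{pisier}).} There is an absolute constant $\delta\in(0,\,1)$ such that a uniformly distributed subspace $E\subset\R^k$ of any given dimension at most $2k/3$ satisfies
$$
\|v\|_{l_1^k}\ge\delta\sqrt k\,|v|,\quad v\in E,
$$
with probability tending to $1$ as $k\to\infty$.
\end{trma}

Let $v_{S^c}$ be the restriction of $v\in\R^k$ to the complement of a set $S$. Since $\|v\|_{l_1^k}\le\sqrt{|S|}\,|v|+\sqrt k\,|v_{S^c}|$, a subspace from Theorem \ref{kashin} has the property
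\begin{align}
\label{spread}
|v|\le C_0|v_{S^c}|\quad\text{for all }v\in E,\ |S|\le c_0k,
\end{align}
where $C_0=2/\delta$, $c_0=\delta^2/4$.

From now on, $W_+$ is chosen so that both $W_+$ and $W_-$ satisfy \eqref{spread}. Let $S\subset\{1,\,\dots,\,m\}$, $|S|=\lfloor c_0m\rfloor$. By \eqref{spread}, there are linear maps $R_S^\pm:\R^m\to W_\pm$ of norm at most $C_0$ that are the identity on $W_\pm$ and vanish on $e_r$ for $r\in S$. To define $R_S^\pm$, we restrict a vector to $S^c$, project it orthogonally onto the restriction of $W_\pm$, and take the preimage in $W_\pm$.

We set $R_S=I\otimes(R_S^++R_S^-)$. Then $\|R_S\|\le2C_0$ and $\Pi R_S=P_+\otimes R_S^++P_-\otimes R_S^-$. By \eqref{h_def},
\begin{align}
\label{recov}
\Pi R_Sy=y,\quad y\in H.
\end{align}

Let $\mathcal L$ be the set of all vectors $R_Su$, where $S$ is as above, and $u\in\R^{2N}$ has at most $qm$ non-zero coordinates, each belonging to $N^{-1}\Z\cap[-N^2,\,N^2]$. This set does not depend on $V_+$. By \eqref{param},
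\begin{align}
\label{card}
\log|\mathcal L|\lesssim m+qm\log N\lesssim m^{11/2}\log m.
\end{align}

\begin{Lem}
\label{discr}
Suppose that $V_+$ and $V_-$ satisfy \eqref{spread}. Then for every $y\in H$ with $\|y\|_\xi\le N$ there is $\tilde y\in\mathcal L$ such that
$$
|\tilde y|\lesssim m^\alpha\|y\|_\xi,\qquad|y-\Pi\tilde y|\lesssim\|y\|_\xi+N^{-1/2}.
$$
\end{Lem}

\begin{proof}
We write $y=u+z$, where $u_r$ consists of $q$ coordinates of $y_r$ of largest modulus, $1\le r\le m$. By Lemma \ref{khin} and \eqref{norm_def},
\begin{align}
\label{z_est}
|z|\le\Bigl(\sum_{r=1}^m|z_r|^p\Bigr)^{1/p}\le2m^\alpha\|y\|_\xi.
\end{align}

First we estimate $|u|$. Let $S'\subset\{1,\,\dots,\,b\}$ be the union of the supports of the vectors $u_r$. Then $|S'|\le qm\le c_0b$. The vectors $(I\otimes Q_\pm)y$ belong to $V_\pm\otimes\R^m$. We apply \eqref{spread} with the set $S'$ to their $m$ components and sum the squares. The restriction to the complement of $S'$ commutes with $I\otimes Q_\pm$ and annihilates $u$. Hence
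\begin{align}
\label{u_est}
|u|\le|y|\le C_0|z|\le2C_0m^\alpha\|y\|_\xi\le N^2.
\end{align}

Now let $S$ consist of $\lfloor c_0m\rfloor$ indices $r$ with the largest $|z_r|$, and let $w=\sum_{r\notin S}z_r\otimes e_r$. By \eqref{z_est},
$$
|w|\le|S|^{-\alpha}\Bigl(\sum_{r=1}^m|z_r|^p\Bigr)^{1/p}\lesssim\|y\|_\xi.
$$
Since $R_Sz=R_Sw$, it follows from \eqref{recov} that $y=\Pi R_Su+\Pi R_Sw$. Let $u'$ be obtained by rounding the coordinates of $u$ towards zero to points of $N^{-1}\Z$. Then $|u'|\le|u|$ and $|u-u'|\le(2/N)^{1/2}$. By \eqref{u_est}, the vector $\tilde y=R_Su'$ has the required properties.
\end{proof}

\section{Proofs of Theorems \ref{main1} and \ref{main2}}

\begin{proof}[Proof of Theorem \ref{main1}]
It suffices to consider $n$ greater than an absolute constant. Let $m$ be the largest multiple of $3$ with $m^9\le n$, and let $b=2\lfloor n/m\rfloor$. Then \eqref{param} holds, and $n=N+k$ with $0\le k<m$. We set
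$$
\lambda=m^{2\alpha/3}\in[1,\,m^{1/3}].
$$

Let $\mathcal X$ be the set of $2N\times N$ matrices $X$ with columns in $\mathcal L+J\mathcal L$ such that $\|X\|_{\HS}^2\le\lambda^2N$. By \eqref{param} and \eqref{card},
$$
\log|\mathcal X|\le2N\log|\mathcal L|\lesssim m^{29/2}\log m,\qquad b^2/\lambda^4\ge m^{44/3}.
$$
Since $29/2<44/3$, Theorems \ref{edge} and \ref{kashin} allow us to fix $V_+$ so that $V_+$ and $V_-$ satisfy \eqref{spread} and
\begin{align}
\label{all_x}
\Phi(\Pi X)^2\ge cN/\lambda\quad\text{for all }X\in\mathcal X.
\end{align}
We set
$$
Y=(H,\,\|\cdot\|_\xi)\oplus_pl_p^k.
$$
This space has dimension $n$ and embeds isometrically into $L_p$. We also equip it with the inner product of $H\oplus\R^k$.

Let $T:l_p^n\to Y$ be an isomorphism, $\|T\|_{l_p^n\to Y}=1$, $\|T^{-1}\|_{Y\to l_p^n}=\Delta$. For $1\le j\le N$, we denote by $t_j$ and $s_j$ the components in $H$ of the vectors $Te_j$ and $(T^{-1})^*e_j$. Then $\|t_j\|_\xi\le1$, and $\sum_{j=1}^N|\langle s_j,\,y\rangle|^p\le\Delta^p\|y\|_\xi^p$ for $y\in H$. We average this inequality over $y=g$ and apply Lemma \ref{gener}. This gives
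\begin{align}
\label{beta}
\beta:=\frac1N\sum_{j=1}^N\|Js_j\|_\xi\le\Bigl(\frac1N\sum_{j=1}^N\|Js_j\|_\xi^p\Bigr)^{1/p}\le\Bigl(\frac2{mN}\Bigr)^\alpha\Delta.
\end{align}

We claim that $\beta>\gamma/\lambda$, where $\gamma\in(0,\,1)$ is a sufficiently small absolute constant. Assume the contrary. We set $a_j=(\|Js_j\|_\xi+\gamma/\lambda)^{1/2}$. Then
\begin{align}
\label{aj}
\|a_jt_j\|_\xi\le a_j,\qquad\|a_j^{-1}Js_j\|_\xi\le a_j,\qquad\sum_{j=1}^Na_j^2\le2\gamma N/\lambda.
\end{align}
Let $M$ be the $2N\times N$ matrix with columns $a_jt_j+a_j^{-1}s_j$.

For $v\in\R^N$, consider the vectors
$$
v'=\sum_{j=1}^Nv_ja_jTe_j,\qquad v''=\sum_{j=1}^Nv_ja_j^{-1}(T^{-1})^*e_j.
$$
We have $|v'+v''|^2\ge4\langle v',\,v''\rangle=4|v|^2$, and $Mv$ is the component of $v'+v''$ in $H$. The other component vanishes for all $v$ in a subspace of codimension at most $k$. Therefore, at most $k$ singular values of $M$ are less than $2$, and
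\begin{align}
\label{phi_m}
\Phi(M)^2\le4m.
\end{align}

We apply Lemma \ref{discr} to the vectors $a_jt_j$ and $a_j^{-1}Js_j$, and obtain vectors $\tilde t_j$, $\tilde s_j\in\mathcal L$. Let $X$ be the matrix with columns $\tilde t_j+J\tilde s_j$. Recall that $J$ is an orthogonal involution commuting with $\Pi$, and that $m^{2\alpha}=\lambda^3$. By \eqref{aj},
$$
\|X\|_{\HS}^2\lesssim m^{2\alpha}\gamma N/\lambda=\gamma\lambda^2N,\qquad\|M-\Pi X\|_{\HS}^2\lesssim\gamma N/\lambda+1.
$$
Hence $X\in\mathcal X$ if $\gamma$ is small. From \eqref{phi_prop} and \eqref{phi_m} we get
$$
\Phi(\Pi X)^2\lesssim\gamma N/\lambda+m.
$$
For small $\gamma$ and large $m$ this contradicts \eqref{all_x}, and the claim is proved.

Now \eqref{beta} yields
$$
\Delta\ge\gamma\lambda^{-1}(mN/2)^\alpha\gtrsim N^\alpha m^{\alpha/3}\gtrsim n^{\alpha+\alpha/27}.
$$
\end{proof}

The next proof uses the classical device of maximizing a determinant, as in the theorems of Auerbach, John and Lewis. It is independent of \S\S 2--3 and of the notation used there.

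\begin{proof}[Proof of Theorem \ref{main2}]
We identify $X$ and $Y$ with $\R^n$ so that
$$
\|x\|_X=\sum_{i=1}^K|\langle a_i,\,x\rangle|,\qquad\sum_{i=1}^Ka_ia_i^*=I.
$$
We may assume that $a_i\ne0$ for all $i$. For all vectors $x$ and matrices $F$, we have
\begin{align}
\label{x_prop}
\|x\|_X\le\sqrt K\,|x|,\qquad\|F\|_{X\to Y}\le\max_i\|Fa_i\|_Y;
\end{align}
the second inequality follows from $Fx=\sum_i\langle a_i,\,x\rangle Fa_i$.

Let $B_Y$ be the unit ball of $Y$, and let $h=K^{1/3}$. We choose $y_1,\,\dots,\,y_K\in B_Y$ and $\Theta\in\mathrm{conv}\,\{yy^*:\;y\in B_Y\}$ that maximize the determinant of
$$
\Sigma=TT^*+h\Theta,\quad\text{where }\ T=\sum_{i=1}^Ky_ia_i^*.
$$
The maximum is positive, and $\|T\|_{X\to Y}\le1$. Moreover, $\|\Theta^{1/2}\|_{l_2^n\to Y}\le1$, since $\langle\Theta f,\,f\rangle\le\|f\|_{Y^*}^2$. We set
$$
\Lambda=\max_{y\in B_Y}\langle\Sigma^{-1}y,\,y\rangle,\qquad\delta_i=\langle(I-T^*\Sigma^{-1}T)a_i,\,a_i\rangle.
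$$

Let us show that
\begin{align}
\label{delta}
\delta_i\le1/\Lambda,\quad1\le i\le K.
\end{align}
We write $a=a_i/|a_i|$, $\Sigma_0=T(I-aa^*)T^*+h\Theta$. Then $\Sigma=\Sigma_0+(Ta)(Ta)^*$, and so $|a_i|^2\det\Sigma_0=\delta_i\det\Sigma$. We may assume that $\delta_i>0$; then $\Sigma_0$ is invertible and $\Sigma_0^{-1}\ge\Sigma^{-1}$. If $y_i$ is replaced by $\pm y$, where $y\in B_Y$, then $\Sigma_0$ does not change, and $Ta$ becomes $z\pm|a_i|y$ with $z=Ta-|a_i|y_i$. The mean of the two new determinants is
$$
\bigl(1+\langle\Sigma_0^{-1}z,\,z\rangle+|a_i|^2\langle\Sigma_0^{-1}y,\,y\rangle\bigr)\det\Sigma_0\ge\delta_i\langle\Sigma^{-1}y,\,y\rangle\det\Sigma.
$$
It does not exceed $\det\Sigma$, which proves \eqref{delta}.

The maximality with respect to $\Theta$ implies that $\tr\bigl(\Sigma^{-1}(yy^*-\Theta)\bigr)\le0$ for $y\in B_Y$. Hence
$$
h\Lambda\le h\,\tr(\Sigma^{-1}\Theta)=n-\tr(T^*\Sigma^{-1}T)=\sum_{i=1}^K\delta_i\le K/\Lambda,
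$$
and $\Lambda\le(K/h)^{1/2}=K^{1/3}$.

It remains to correct the small singular values of $T$. Given $\varepsilon>0$, we set $\Theta_\varepsilon=\Theta+\varepsilon I$, $\Sigma_\varepsilon=TT^*+h\Theta_\varepsilon$. Let $\Theta_\varepsilon^{-1/2}T=US$, where $U$ is orthogonal and $S\ge0$. We set
$$
T_\varepsilon=\Theta_\varepsilon^{1/2}U(S^2+hI)^{1/2}.
$$
Then $T_\varepsilon T_\varepsilon^*=\Sigma_\varepsilon\ge\Sigma$. So $|T_\varepsilon^{-1}y|^2\le\Lambda$ for $y\in B_Y$, and $\|T_\varepsilon^{-1}\|_{Y\to X}\le\sqrt{K\Lambda}$ by \eqref{x_prop}.

Further, $T_\varepsilon-T=\Theta_\varepsilon^{1/2}US_1$, where $S_1=(S^2+hI)^{1/2}-S$ satisfies
$$
S_1^2\le h^2(S^2+hI)^{-1}=h(I-T^*\Sigma_\varepsilon^{-1}T).
$$
By \eqref{x_prop} and \eqref{delta}, we get $\limsup_{\varepsilon\to0}\|T_\varepsilon-T\|_{X\to Y}\le\sqrt{h/\Lambda}$. Therefore,
$$
d(X,\,Y)\le\sqrt{K\Lambda}\,\bigl(1+\sqrt{h/\Lambda}\bigr)=\sqrt K\,(\sqrt\Lambda+\sqrt h)\le2K^{2/3}.
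$$
\end{proof}

\begin{Rem}
{\rm The gain over $n^\alpha$ in Theorem \ref{main1} is $m^{\alpha/3}$. The union bound over $\mathcal X$ forces $m$ to be a small power of $n$, and we have not optimized this power. We do not know whether $D_1(n)=n^{2/3+o(1)}$.}
\end{Rem}

\end{document}
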